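\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\W}{\mathcal W}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sln}{\mathfrak{sl}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\Res}{\mathop{\rm res}\nolimits}

\begin{document}
\title{Rational quotients of the two-parameter $\W_\infty$ algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rational and the $C_2$-cofinite simple quotients of the universal vertex algebra $\W(c,\la)$, away from the two curves on which it becomes linear. They are exactly the minimal models of the principal $W$-algebras of type $A$. Every other simple quotient has irreducible modules of all complex conformal weights. We also show that $\W_k(\sln_N)$ at a non-critical level is rational or $C_2$-cofinite only if $k$ is a non-degenerate admissible level. The modules are obtained from plane partitions placed on an infinite pedestal, by continuation in the height of the pedestal.
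\end{abstract}
\maketitle

\section{Introduction}
A basic question about a family of vertex algebras is which of its members are rational. It has two parts: one has to prove rationality at certain special points, and to exclude all other points. For the Virasoro algebra both parts are classical, see \cite{W}. For larger algebras the second part is difficult, since the maximal ideal of the universal algebra is usually unknown.

In this paper we consider the vertex algebra $\W(c,\la)$, which has one strong generator in each of the weights $2,3,4,\dots$. It was predicted in physics, see \cite{GG,P1}, and constructed by Linshaw \cite{L}. Its quotients include the principal $W$-algebras of type $A$ and the corner vertex algebras of \cite{GR}, see \cite{CL}. Here are some rational quotients found earlier.

\begin{itemize}
\item The minimal models, that is, the simple algebras $\W_k(\sln_N)$ with $k+N=P/Q$, where $P,Q\ge N$ are coprime integers. Such $k$ are called non-degenerate admissible levels. These algebras were singled out in \cite{FKW}. Arakawa proved that they are $C_2$-cofinite and rational \cite{A1,A2}.
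\item The parafermion algebras of $\sln_2$ at positive integer levels \cite{ALY}, and more generally the cosets of $\widehat\gl_n$ in $\widehat\sln_{n+1}$ at such levels \cite{ACL}.
\item The Heisenberg cosets of the rational subregular $W$-algebras of type $A$ \cite{CL}.
\end{itemize}

The algebras in the last two items turned out to be isomorphic to minimal models. We show that this is a general fact.

\begin{itemize}
\item Let $\la\neq0$ and $4\la(c-1)\ne1$. Then the simple quotient of $\W(c,\la)$ either is a minimal model, or has irreducible modules of all complex lowest weights. See Theorem \ref{main thm}.
\item The converse of Arakawa's theorems holds in type $A$: if $k\ne-N$ and $\W_k(\sln_N)$ is rational or $C_2$-cofinite, then $k$ is a non-degenerate admissible level. See Theorem \ref{WN thm}.
\end{itemize}

We do not know of an earlier proof of the first statement, or of the second one for general $N$. On the two excluded curves $\W(c,\la)$ reduces to the linear algebras $\W_\infty$ and $\W_{1+\infty}$. These belong to the theory of Lie algebras, cf. \cite{KR,FKRW}, and Theorem \ref{main thm} makes no claim about them.

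\medskip

Our method comes from the paper of Jimbo and Mukhin \cite{JM}. They construct modules over a quantum toroidal algebra from collections of boxes, with matrix coefficients given by residues of $\ell$-weights taken along an ordering of the boxes. They pass from a module with a prohibited box to a continuous family of modules by filling an infinite pedestal and letting its height become generic.

We apply this procedure to the simple vacuum module, viewed as a module over the affine Yangian of $\gl_1$. The task is to show that the new modules are annihilated by the unknown maximal ideal. The vacuum module need not be tame, so explicit bases such as those of \cite{JM,FM} are not available. We therefore raise the pedestal by one layer at a time. The boxes of one layer have distinct positions, and the required residues can be computed.

The description of $\W_\infty$-modules by plane partitions with a prohibited box and with boundary conditions goes back to \cite{FJMM,BFM,P2}. The appearance of minimal models from two prohibited boxes is discussed in \cite{HM,AP}. We use the Yangian action and its coproduct from \cite{SV,MO}, and the idea of continuation in the rank from \cite{P1}. Formula \eqref{pairing} is an additive version of the pairing in the shuffle algebra \cite{N}, and the polynomials $K_n$ below are additive versions of the commuting elements of \cite{FHHSY}, see also \cite{T}.

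\medskip

The text is organized in the following way. In Section \ref{sec:W} we state the main theorems and reduce them to a question about a one-parameter family of modules. In Section \ref{sec:Y} we translate this question into a statement about residues, Proposition \ref{step prop}. In Section \ref{sec:ped} we verify that statement for three kinds of pedestals. The proofs are completed in Section \ref{sec:proof}.

\section{The two-parameter $\W_\infty$ algebra}\label{sec:W}

Fix $h_1,h_2,h_3\in\C^\times$ with $h_1+h_2+h_3=0$, and $\xi\in\C^\times$. Set
\[
\sigma=h_1h_2h_3,\qquad \kappa=-\xi/\sigma .
\]
We number the modes of all fields in such a way that $x_n$ lowers the degree by $n$.

\subsection{The main theorems}
We recall the following facts from \cite{L}. The vertex algebra $\W(c,\la)$ is defined over $\C[c,\la]$. It is generated by a conformal vector of central charge $c$ and a primary vector $W^3$ of weight $3$ with $W^3_{3}W^3=c/3$. It has an automorphism which changes the sign of $W^3$. For $N\ge3$ and generic $k$, the universal principal $W$-algebra $\W^k(\sln_N)$ of central charge $c$ is a quotient of $\W(c,\la)$ with
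\begin{equation}\label{curve}
\la=\frac{N^2-1}{(N-2)\bigl(3N^2-N-2+c(N+2)\bigr)} .
\end{equation}
We denote the simple graded quotients by $\W_{c,\la}$ and $\W_k(\sln_N)$. The trivial algebra $\C$ is counted as a minimal model.

We use the parametrization
\begin{equation}\label{param}
c=\prod_{i=1}^3(\xi/h_i-1),\qquad \la^{-1}=\prod_{i=1}^3(\xi/h_i-2).
\end{equation}
For $\xi=Nh_3$ it gives \eqref{curve} and the central charge of $\W^k(\sln_N)$ with $k+N=-h_1/h_2$. Every pair $(c,\la)$ with $\la\ne0$ and $4\la(c-1)\ne1$ has the form \eqref{param}. Namely, one takes for $\xi/h_i$ the roots of
\[
3\mu^3-(\la^{-1}-c+7)\mu^2-(4c-4-\la^{-1}).
\]

We call $(h,\xi)$ \emph{minimal} if, after a permutation of the $h_i$, we have $\xi=Nh_3$ with $N\in\Z_{>0}$, and either $N=1$ or $-h_1/h_2=P/Q$ with coprime integers $P,Q\ge N$.

\begin{thm}\label{main thm}
Let $\la\ne0$ and $4\la(c-1)\ne1$, and write $(c,\la)$ in the form \eqref{param}. If $(h,\xi)$ is minimal, then $\W_{c,\la}$ is a minimal model. Otherwise, for every $\Delta\in\C$ it has an irreducible positive energy module of lowest conformal weight $\Delta$.

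In particular, $\W_{c,\la}$ is rational if and only if it is $C_2$-cofinite, if and only if it is a minimal model.
\end{thm}

\begin{thm}\label{WN thm}
Let $N\ge2$ and $k\ne-N$. If $k$ is not a non-degenerate admissible level, then $\W_k(\sln_N)$ has irreducible positive energy modules of all complex lowest conformal weights. In particular, it is neither rational nor $C_2$-cofinite.
\end{thm}

We prove these theorems in Section \ref{sec:proof}.

\subsection{Continuation in the rank}
Let $b_1,\dots,b_N$ be free bosons,
\[
[b_{i,m},b_{j,n}]=m\kappa_0\,\delta_{i,j}\delta_{m+n,0},\qquad \kappa_0=-1/(h_1h_2).
\]
Set $\rho_j=j-(N+1)/2$ and consider the normally ordered fields
\begin{align}
J&=\sum_jb_j,\qquad T=\frac1{2\kappa_0}\sum_jb_j^2-h_3\sum_j\rho_j\,\partial b_j,\label{fields}\\
W&=\frac1{6\kappa_0^2}\sum_jb_j^3+\frac\sigma4\sum_{i<j}(b_i\partial b_j-b_j\partial b_i)
+\frac\sigma2\sum_j\rho_j\,b_j\partial b_j+\frac{h_3^2}4\sum_j\rho_j^2\,\partial^2b_j .\notag
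\end{align}
For each $j$, the boson $d=(b_{j+1}-b_j)/2$ enters these fields only through the Virasoro field $d^2/\kappa_0-h_3\partial d$. They are generators of weights $1,2,3$ in the free field realization \cite{FL} of the tensor product of a Heisenberg algebra and $\W^k(\sln_N)$, $k+N=-h_1/h_2$. They generate this tensor product, because $\W^k(\sln_N)$ is generated by its vectors of weights $2$ and $3$ for all $k\neq-N$, see the appendix of \cite{ALY}.

With $\xi=Nh_3$ we have
\begin{equation}\label{comm}
\begin{gathered}
{}[J_m,J_n]=m\kappa\,\delta_{m+n,0},\qquad [T_m,J_n]=-nJ_{m+n},\\
[W_0,J_n]=-nT_n,\qquad [T_n,W_0]=2nW_n+\gamma_nJ_n,
\end{gathered}
\end{equation}
where the numbers $\gamma_n$ depend polynomially on $N$.

Let $\mathcal F$ be the free associative algebra on the symbols $J_n,T_n,W_n$. By Wick's theorem, the vacuum expectation value of $x\in\mathcal F$ is a finite sum of expressions
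\[
\sum_{1\le i_1<\dots<i_r\le N}P(i_1,\dots,i_r,N)
\]
with fixed polynomials $P$. Hence it is a polynomial in $N$ with coefficients in $\C[h_1^{\pm1},h_2^{\pm1}]$. Let $\langle x\rangle_\xi$ be its value at $N=\xi/h_3$, and set
\[
V_\xi=\mathcal F/\{x\mid \langle\mathcal Fx\rangle_\xi=0\}.
\]

An identity between matrix coefficients which is polynomial in $N$ and holds for all positive integers $N$ holds in $V_\xi$. We refer to this argument as continuation. It shows that $V_\xi$ is $\Z_{\ge0}$-graded with one-dimensional component of degree zero, and that $J,T,W$ are mutually local, translation covariant fields satisfying the vacuum axiom. So $V_\xi$ is a vertex algebra with conformal vector $T$, in which \eqref{comm} holds. It is simple by construction.

Since $\kappa\ne0$, the algebra $V_\xi$ is the tensor product of the Heisenberg algebra generated by $J$ and its commutant $\bar V_\xi$.

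\begin{lem}\label{ident lem}
If $\xi=Nh_3$ with $N\in\Z_{\geq2}$, then $\bar V_\xi\simeq\W_k(\sln_N)$, where $k+N=-h_1/h_2$. If both products in \eqref{param} are non-zero, then $\bar V_\xi\simeq\W_{c,\la}$.
\end{lem}
\begin{proof}
The first statement holds by construction. For any $\xi$, the algebra $\bar V_\xi$ is generated by
\[
\bar T=T-\frac{J_{-1}J}{2\kappa},\qquad
\bar W=W-\frac{J_{-1}T}{\kappa}+\frac{J_{-1}^2J}{3\kappa^2}-\frac{\xi^2-h_3^2}{48}\,\partial^2J .
\]
By Wick's theorem and continuation, $\bar T$ has central charge $c$, the vector $\bar W$ is primary, and $\bar W_3\bar W=c/(24\kappa\la)$.

Compare the vacuum expectation value of a word in the modes of $\bar T$ and $\sqrt{8\kappa\la}\,\bar W$ with that of the same word in $\W(c,\la)$. They agree when $\xi=Nh_3$, $N\ge3$, and $h$ is generic. Such points are Zariski dense. If the word contains an odd number of modes of $\bar W$, it follows that both values vanish identically. Otherwise both are rational functions of $(h,\xi)$, regular where $\la$ is finite, so they agree there. A simple graded vertex algebra with one-dimensional component of degree zero is determined by these values.
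\end{proof}

\subsection{A family of modules}
Write $\xi=\xi'+\xi''$ with $\xi',\xi''\ne0$. We mark the objects related to $V_{\xi'}$ and $V_{\xi''}$ by primes. In $V_{\xi'}\otimes V_{\xi''}$ set
\begin{align}
J&=J'+J'',\qquad T=T'+T''+\tfrac12(\xi''\partial J'-\xi'\partial J''),\label{coproduct}\\
W&=W'+W''+\tfr\sigma4(J'\partial J''-J''\partial J')+\tfrac14(\xi''\partial T'-\xi'\partial T'')
+\tfrac1{16}(\xi''^2\partial^2J'+\xi'^2\partial^2J'').\notag
\end{align}
For integer ranks this is the result of splitting the bosons in \eqref{fields} into the first $N'$ and the last $N''$. By continuation in $N',N''$, the vacuum expectation values of these fields are $\langle\,\cdot\,\rangle_\xi$. So, if $\B$ is the vertex subalgebra which they generate, then
\[
V_\xi=\B/I,
\]
where $I$ is the maximal graded ideal of $\B$.

The algebra $V_{\xi'}\otimes V_{\xi''}$ is the tensor product of the Heisenberg algebra generated by $J'$ and its commutant. For $j(z)\in\C((z))$, let $Y_j$ be the module structure on the same space in which $J'(z)$ is replaced by $J'(z)+j(z)$ and the commutant acts as before. Let $v$ be the vacuum vector and let $v^*$ be the projection to degree zero. Then
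\begin{equation}\label{symbol}
v^*Y_j(x,z)v=P_x[j],
\end{equation}
where $P_x[j]$ is a polynomial in $j,\partial j,\partial^2j,\dots$ with constant coefficients.

For $A\in\C$, let $\M_A$ be the graded module corresponding to $j=A\kappa'/z$. We say that $A$ is \emph{allowed} if $P_x[A\kappa'/z]=0$ for all $x\in I$. Equivalently, the zero modes of all elements of $I$ annihilate $v\in\M_A$. The value $A=0$ is allowed.

\begin{lem}\label{family lem}
If infinitely many values of $A$ are allowed, then $\bar V_\xi$ has irreducible positive energy modules of all complex lowest conformal weights.
\end{lem}
\begin{proof}
The condition is polynomial in $A$, so all $A\in\C$ are allowed. The action of the zero modes on $v\in\M_A$ then gives a character of the Zhu algebra of $V_\xi$, and by restriction a character of the Zhu algebra of $\bar V_\xi$. By \cite{Z}, it comes from an irreducible positive energy module. By \eqref{coproduct}, the lowest conformal weight is
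\[
\frac{A^2\kappa'}2-\frac{\xi''A\kappa'}2-\frac{(A\kappa')^2}{2\kappa}=\frac{\kappa'\xi''}{2\xi}\,A(A-\xi).
\]
This polynomial takes all complex values.
\end{proof}

\section{The affine Yangian of $\gl_1$}\label{sec:Y}

\subsection{The action}
On $\M_A$ define the operators
\begin{gather*}
D=W_0+\frac\xi2T_0+\frac\sigma2\sum_{n>0}nJ_{-n}J_n,\\
e_0=J_{-1},\qquad f_0=J_1,\qquad e_{r+1}=[D,e_r],\qquad f_{r+1}=[f_r,D].
\end{gather*}
We define $e(F)$ and $f(F)$ for $F\in\C[z_1,\dots,z_n]$ by linearity from
\[
e(z_1^{r_1}\cdots z_n^{r_n})=e_{r_n}\cdots e_{r_1},\qquad f(z_1^{r_1}\cdots z_n^{r_n})=f_{r_1}\cdots f_{r_n}.
\]
Set
\begin{gather*}
\zeta(u)=\frac{(u+h_1)(u+h_2)(u+h_3)}u,\qquad \varphi(u)=\frac{\zeta(u)}{\zeta(-u)}=\prod_{i=1}^3\frac{u+h_i}{u-h_i},\\
\psi'(u)=\frac{u-A-\xi'}{u-A},\qquad \psi''(u)=\frac{u-\xi}{u-\xi'},\qquad \psi=\psi'\psi''.
\end{gather*}

\begin{prop}[\cite{SV,MO}]\label{Y prop}
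The commutator $[f_s,e_r]$ depends only on $r+s$. The series $\Psi(u)=1+\sigma\sum_{r\ge0}[f_0,e_r]u^{-r-1}$ satisfies
\begin{equation}\label{l-weight}
\Psi(u)\,e(F)v=\psi(u)\,e\Bigl(F\prod_{i=1}^n\varphi(u-z_i)\Bigr)v,
\end{equation}
where rational functions are expanded in $u^{-1}$.
\end{prop}
\begin{proof}
On the Fock module with $b_{j,0}=\kappa_0A_j$, the operator $D$ equals, up to an additive constant,
\begin{multline*}
\frac1{2\kappa_0^2}\sum_j\sum_{m,n>0}(b_{j,-m-n}b_{j,m}b_{j,n}+b_{j,-m}b_{j,-n}b_{j,m+n})\\
+\sum_j\sum_{n>0}\Bigl(\frac{a_j}{\kappa_0}+\frac{\sigma(n-1)}2\Bigr)b_{j,-n}b_{j,n}
+\sigma\sum_{i<j}\sum_{n>0}n\,b_{j,-n}b_{i,n},
\end{multline*}
where $a_j=A_j+(j-1)h_3$. By \cite{SV,MO}, this operator and $J_{\pm1}$ define the action of the affine Yangian on the tensor product of $N$ Fock modules, with highest $\ell$-weight $\prod_j(u-a_j-h_3)/(u-a_j)$. The two assertions are the relations (Y3), (Y4), (Y4$'$) in the presentation of \cite{T}, with the sign of $f_r$ reversed. Take $A_j=A$ for $j\le N'$ and $A_j=0$ for $j>N'$, and continue in $N',N''$.
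\end{proof}

The formulas \eqref{comm}, \eqref{coproduct} and those of the present subsection are symmetric in $h_1,h_2,h_3$. Therefore, in the rest of this section and in Section \ref{sec:ped}, the $h_i$ may be permuted while the algebras $V_\xi$, $V_{\xi'}$, $V_{\xi''}$ are kept fixed.

\subsection{Matrix coefficients}
For $G\in\C[z_1,\dots,z_n]$ define the symmetric polynomial
\[
R_G=\sum_{\pi\in\mathfrak S_n}G(z_{\pi(1)},\dots,z_{\pi(n)})\prod_{r<s}\zeta(z_{\pi(s)}-z_{\pi(r)}).
\]
For polynomials $R,F$ set
\[
\langle R,F\rangle_\psi=\oint\frac{R\,F\,\prod_i\psi(z_i)}{\prod_{i<j}\zeta(z_i-z_j)}\prod_i\frac{dz_i}{2\pi\sqrt{-1}},
\]
where the contours are circles with $1\ll|z_1|\ll\dots\ll|z_n|$. Let $\V_n(\psi)$ be the space of all functionals $\langle R_G,\cdot\,\rangle_\psi$.

\begin{lem}\label{pairing lem}
The vectors $e(F)v$ span the submodule $\B v\subset\M_A$ generated by $v$, and
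\begin{equation}\label{pairing}
v^*f(G)e(F)v=\sigma^{-n}\langle R_G,F\rangle_\psi .
\end{equation}
\end{lem}
\begin{proof}
We have $f_sv=0$. By Proposition \ref{Y prop}, the vector $f_se(F)v$ is a sum of $n$ terms. The $i$th term is obtained by multiplying $F$ by
\[
\sigma^{-1}z_i^s\psi(z_i)\prod_{j<i}\varphi(z_i-z_j)
\]
and integrating out $z_i$ over a large circle. Repeating this, we get a sum over $\pi\in\mathfrak S_n$, where the variables are removed in the order $z_{\pi(n)},\dots,z_{\pi(1)}$. The factors $\varphi$ in the term corresponding to $\pi$ are
\[
\prod_{r<s,\ \pi(r)<\pi(s)}\varphi(z_{\pi(s)}-z_{\pi(r)})
=\frac{\prod_{r<s}\zeta(z_{\pi(s)}-z_{\pi(r)})}{\prod_{i<j}\zeta(z_i-z_j)} .
\]
This gives \eqref{pairing}.

The span of the vectors $e(F)v$ is graded and stable under $D$, $e_r$, $f_r$. By \eqref{comm},
\[
[D,J_n]=-n\bigl(T_n+\tfrac12\xi(1-|n|)J_n\bigr).
\]
In particular, $e_1=T_{-1}$ and $f_1=T_1$. So the span is stable under all $J_n$, hence under all $T_n$, hence under $W_0$, and hence under all $W_n$.
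\end{proof}

\subsection{Adding one layer}
Set
\[
K_n=\prod_{i<j}\bigl((z_i-z_j)^2-h_3^2\bigr),\qquad
g(u)=\frac{(u-h_1)(u-h_2)}{u(u+h_3)}=\frac{\zeta(-u)}{u^2-h_3^2}.
\]

\begin{lem}\label{K lem}
There are polynomials $G_n$, depending only on $h$, such that
\[
\exp\Bigl(-h_3\sum_{n>0}\frac{J_nt^n}n\Bigr)=\sum_{n\ge0}f(G_n)\,t^n,\qquad R_{G_n}=(-h_3)^nK_n .
\]
\end{lem}
\begin{proof}
Denote the exponential by $H=\sum H_nt^n$. From $[T_1,J_n]=-nJ_{n+1}$ we get $[T_1,H]=-\partial_tH-h_3J_1H$. In other words,
\[
nH_n=H_{n-1}f_1-(f_1+h_3f_0)H_{n-1}.
\]
This defines $G_n$ recursively. Set $U_i=\prod_{j\ne i}g(z_i-z_j)$ and $\tilde U_i=\prod_{j\ne i}g(z_j-z_i)$. By induction,
\[
nR_{G_n}=(-h_3)^{n-1}K_n\sum_{i=1}^n\bigl(z_i\tilde U_i-(z_i+h_3)U_i\bigr).
\]
We have $g(u)=g(-u-h_3)=1+h_1h_2/(u(u+h_3))$. So the function $(u+h_3)\prod_jg(u-z_j)$ has residue $(z_i+h_3)U_ih_1h_2/h_3$ at $u=z_i$, and residue $-z_i\tilde U_ih_1h_2/h_3$ at $u=z_i-h_3$. The expansion at infinity shows that these residues add up to $nh_1h_2$. Hence the sum over $i$ equals $-nh_3$.
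\end{proof}

\begin{prop}\label{step prop}
Suppose that $A$ is allowed, and that
\begin{equation}\label{condition}
\langle K_n,\cdot\,\rangle_{\psi'}\in\V_n(\psi)\qquad\text{for all } n\ge1 .
\end{equation}
Then $A+h_3$ is allowed.
\end{prop}
\begin{proof}
The vectors $x_nv$, $x\in I$, $n\in\Z$, span a graded submodule $\mathcal N\subset\B v$, see \cite[Section 4.5]{LL}. Its component of degree zero vanishes because $A$ is allowed. So, if $e(F)v\in\mathcal N$, then $F$ is annihilated by $\V_n(\psi)$, by \eqref{pairing}. Hence $\langle K_n,F\rangle_{\psi'}=0$.

Let $\rm pr$ be the projection of $\M_A$ onto the subspace where the second tensor factor has degree zero. By \eqref{coproduct}, up to an additive constant we have
\[
D=D'+D''+\xi'T''_0+\sigma\sum_{n>0}nJ''_{-n}J'_n .
\]
Hence ${\rm pr}\,e_r=e_r'\,{\rm pr}$, where $e'_r$ are the operators of the first factor.

Proposition \ref{Y prop} and Lemmas \ref{pairing lem}, \ref{K lem} apply to the first factor alone, with $\psi'$ in place of $\psi$. For $w\in\C^\times$, set $E=\exp(-h_3\sum_{n>0}J'_nw^{-n}/n)$. We obtain
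\[
v^*E\,e(F)v=v^*E\,e'(F)v=\Bigl(-\frac{h_3}{\sigma w}\Bigr)^n\langle K_n,F\rangle_{\psi'} .
\]
Thus $v^*E$ vanishes on $\mathcal N$.

On the other hand, $Ev=v$ and $EJ'(z)E^{-1}=J'(z)+h_3\kappa'/(z-w)$, where the last term is expanded in $z$. By \eqref{symbol}, for $x\in I$ we get
\[
P_x\Bigl[\frac{A\kappa'}z+\frac{h_3\kappa'}{z-w}\Bigr]=v^*E\,Y_{A\kappa'/z}(x,z)v=0 .
\]
The left hand side is a rational function of $z$ and $w$. Setting $w=0$ proves the proposition.
\end{proof}

\subsection{Localization}
Integrate over $z_1$, then over $z_2$, and so on. Then $\langle R,F\rangle_\psi$ becomes a sum of iterated residues at points of $\C^n$, taken from a finite set which does not depend on $R,F$. For a multiset $X$ of $n$ complex numbers, let $\langle R,F\rangle_{\psi,X}$ be the contribution of the orderings of $X$.

Let $X$ consist of distinct points. We introduce local variables $z_x=x+\ve_x$, $x\in X$. For an ordering $\tau=(x_1,\dots,x_n)$ of $X$, set $F_\tau=F(z_{x_1},\dots,z_{x_n})$. Let $\Res_\tau$ be the coefficient of $\prod_x\ve_x^{-1}$ in the expansion in the region $|\ve_{x_1}|\ll\dots\ll|\ve_{x_n}|\ll1$.

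\begin{lem}\label{local lem}
Let $X$ consist of $n$ distinct points.
\begin{enumerate}
\item If $\psi''$ has no zero in $X$, then $\langle K_n,\cdot\,\rangle_{\psi',X}\in\V_n(\psi)$.
\item For any ordering $\tau'$ of $X$ and any $Q\in\C[[\ve_x]]_{x\in X}$, the space $\V_n(\psi)$ contains the functional
\[
F\mapsto\sum_\tau\Res_\tau\Bigl(F_\tau\,Q\prod_x\psi(z_x)\prod_{(x,y)}\varphi(z_y-z_x)\Bigr).
\]
Here the last product is over the pairs such that $x$ precedes $y$ both in $\tau$ and in $\tau'$.
\end{enumerate}
\end{lem}
\begin{proof}
The functional $\langle R_G,\cdot\,\rangle_\psi$ depends only on finite jets of $G$ at finitely many points. These jets can be prescribed independently. For (2), take $G_{\tau'}=Q$ and let all other jets vanish. For (1), take the jets of $(-h_3)^{-n}G_n/\prod_i\psi''(z_i)$ at all orderings of $X$, and let all other jets vanish.
\end{proof}

\section{Three kinds of pedestals}\label{sec:ped}

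A box with coordinates $(i,j,k)\in\Z_{\ge0}^3$ has position $ih_1+jh_2+kh_3$. By \eqref{l-weight}, a box at position $x$ multiplies the $\ell$-weight by $\varphi(u-x)$. Start from the $\ell$-weight $(u-\xi)/u$ of the vacuum, and formally add all boxes with $j<b$ and $k<m$. They form an infinite pedestal of thickness $b$ and height $m$. The product telescopes to the function $\psi$ with
\[
\xi'=bh_2,\qquad A=mh_3 .
\]

In this section we use these values and check \eqref{condition} for all $m\ge0$. By Proposition \ref{step prop}, all values $A=mh_3$ are then allowed. It is convenient to shift all variables by $A$, so that
\[
\psi'(u)=\frac{u-bh_2}u,\qquad \psi''(u)=\frac{u-\beta}{u-\al},\qquad \al=bh_2-mh_3,\qquad \beta=\xi-mh_3 .
\]

The integrand of $\langle K_n,F\rangle_{\psi'}$ is $F\prod_i\psi'(z_i)/\prod_{i<j}g(z_j-z_i)$. Suppose that the first residues have been taken at simple poles $x_1,\dots,x_r$. Then the next one is taken at a pole of
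\begin{equation}\label{next}
\psi'(u)\prod_{i=1}^r\frac{(u-x_i)(u-x_i-h_1-h_2)}{(u-x_i-h_1)(u-x_i-h_2)} .
\end{equation}

\subsection{Pedestals of thickness one}

\begin{prop}\label{thin prop}
Let $\xi\ne h_2$ and $\xi\notin\Z_{\ge0}h_1+\Z_{\ge0}h_3$. Then \eqref{condition} holds for $b=1$ and all $m\ge0$.
\end{prop}
\begin{proof}
For $x_i=(i-1)h_1$ the function \eqref{next} equals $(u-rh_1-h_2)/(u-rh_1)$. By induction, only the set $X=\{0,h_1,\dots,(n-1)h_1\}$ contributes to $\langle K_n,\cdot\,\rangle_{\psi'}$. It does not contain $\beta$, so Lemma \ref{local lem}(1) applies.
\end{proof}

\subsection{Commensurable parameters}\label{sec:comm}
For the rest of this section we assume that
\begin{equation}\label{resonant}
(h_1,h_2,h_3)=(p,q,-p-q),\qquad \xi=ap+bq,\qquad a\ge1,\quad 1\le b\le p,
\end{equation}
where $p,q$ are coprime positive integers and $a,b\in\Z$. Then $\al=bq+m(p+q)$ and $\beta=\al+ap$.

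The boxes of the new layer have distinct positions, which form the set
\[
S=\{ip+jq\mid i\ge0,\ 0\le j<b\}.
\]
For $b<p$ the layer is a strip. For $b=p$ it closes up into a cylinder, and $S$ is the semigroup generated by $p$ and $q$. In both cases
\begin{equation}\label{S series}
(1-t^p)(1-t^q)\sum_{x\in S}t^x=1-t^{bq}.
\end{equation}
We partially order $S$ by declaring that $x$ lies below $x+p$ and $x+q$, whenever these points are in $S$. An \emph{ideal} is a finite subset of $S$ which is closed downwards.

\begin{lem}\label{support lem}
Only orderings all of whose initial segments are ideals contribute to $\langle K_n,\cdot\,\rangle_{\psi'}$.
\end{lem}
\begin{proof}
Let $\{x_1,\dots,x_r\}$ be an ideal, and let $C$ be its complement in $S$. Write $[\,\cdot\,]$ for the indicator of a statement. By \eqref{S series}, the order of \eqref{next} at $y$ is
\[
-[y\in C]+[y-p\in C]+\bigl([y-q\in C]-[y-p-q\in C]\bigr).
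\]
The last difference is non-negative since $C+p\subset C$. So every pole $y$ is simple, $y\in C$, $y-p\notin C$, and the last difference vanishes. If $y-q\in C$, then $y-p-q\in C$, and together with $y\in S$ this gives $y-p\in C$, a contradiction. Thus $y$ is a minimal element of $C$. The lemma follows by induction.
\end{proof}

We call such orderings \emph{standard}. By Lemmas \ref{support lem} and \ref{local lem}(1), it remains to prove that $\langle K_n,\cdot\,\rangle_{\psi',X}\in\V_n(\psi)$ when $X$ is an ideal containing $\beta$. Fix such an $X$. Writing $\beta=ip+jq$ with $j<b$, we find $i>a$. So $\al=(i-a)p+jq$ belongs to $X$.

An \emph{edge} is a pair $(x,x+p)$ or $(x,x+q)$ in $X$. When $p=q=1$ we count these as two different edges. A \emph{diagonal} is a pair $(x,x+p+q)$ in $X$. It belongs to two \emph{triangles}, with third vertices $x+p$ and $x+q$. Each edge belongs to at most two triangles.

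For elements $x<y$ of $X$, compared as integers, set
\[
o_{xy}=[y-x=p+q]-[y-x=p]-[y-x=q],\qquad \omega_{xy}=(\ve_y-\ve_x)^{o_{xy}} .
\]
Then $\varphi(z_y-z_x)=\omega_{xy}\theta_{xy}$, where $\theta_{xy}$ is an invertible power series. For an ordering $\tau$, set $\iota_\tau(x,y)=1$ if $y$ precedes $x$, and $\iota_\tau(x,y)=0$ otherwise. In the first case we say that the pair is \emph{inverted}. Let $d(\tau)$ be the number of inverted edges minus the number of inverted diagonals.

In each triangle $(x,x',y)$ we have $\iota_\tau(x,y)\le\iota_\tau(x,x')+\iota_\tau(x',y)$. Summing over all triangles, we get $d(\tau)\ge0$. Moreover, $d(\tau)=0$ if and only if the following two conditions hold.
\begin{itemize}
\item[(A1)] In each triangle, $\iota_\tau(x,y)=\iota_\tau(x,x')+\iota_\tau(x',y)$.
\item[(A2)] Each inverted edge belongs to two triangles.
\end{itemize}

Let $\tau_0$ be the increasing ordering, and set $\Omega(X)=\prod_{x<y}\omega_{xy}$. We use the convention that $\ve_{bq}=1$ if $bq\notin X$. By \eqref{S series},
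\begin{equation}\label{Omega}
\frac{\ve_{bq}}{\ve_0}\,\Omega(X)=\prod_{x\in X}\ve_x^{-1}\prod_{x<y}(1-\ve_x/\ve_y)^{o_{xy}} .
\end{equation}
Expanding the last product, we obtain for $x,y\in X$
\begin{equation}\label{paths}
\Res_{\tau_0}\Bigl(\frac{\ve_y}{\ve_x}\,\frac{\ve_{bq}}{\ve_0}\,\Omega(X)\Bigr)
=\sum_{x=x_0<x_1<\dots<x_r=y}\ \prod_{i=1}^r(-o_{x_{i-1}x_i}),
\end{equation}
where the sum is over chains in $X$. For $x=y$ the value is $1$. Formulas \eqref{Omega} and \eqref{paths} hold for every non-empty ideal.

Define
\begin{equation}\label{Gamma}
\Gamma(\tau,\tau')=\Res_\tau\Bigl(\frac{\ve_\beta}{\ve_\al}\,\frac{\ve_{bq}}{\ve_0}
\prod_{x<y}\omega_{xy}^{1-\iota_\tau(x,y)-\iota_{\tau'}(x,y)}\Bigr).
\end{equation}
Only pairs on which $\tau$ and $\tau'$ agree occur in the product. So $\Gamma$ is symmetric, and depends only on the sets of inverted edges and diagonals. The function in \eqref{Gamma} is homogeneous of degree $-n+d(\tau)+d(\tau')$. Hence $\Gamma(\tau,\tau')=0$ unless $d(\tau)=d(\tau')=0$.

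\begin{lem}\label{reduction lem}
Suppose that the indicator function of the set of standard orderings of $X$ is a linear combination of the functions $\Gamma(\,\cdot\,,\tau')$. Then $\langle K_n,\cdot\,\rangle_{\psi',X}\in\V_n(\psi)$.
\end{lem}
\begin{proof}
Set $\theta_\tau=\prod_{x<y}\theta_{xy}^{\iota_\tau(x,y)}$. Since $\varphi(-u)=\varphi(u)^{-1}$, the last product in Lemma \ref{local lem}(2) equals
\[
\prod_{x<y}\varphi(z_y-z_x)^{1-\iota_\tau(x,y)-\iota_{\tau'}(x,y)} .
\]
Choose $Q$ so as to cancel all invertible factors which do not depend on $\tau$. What remains is $F_\tau/\theta_\tau$ times the function in \eqref{Gamma}. The latter has degree at least $-n$, so only the constant term of $F_\tau/\theta_\tau$ contributes. Therefore $\V_n(\psi)$ contains the functionals
\[
F\mapsto\sum_\tau\Gamma(\tau,\tau')\,\frac{F(\tau)}{\theta_\tau(0)} .
\]

The ratio $K_n/\prod_{x<y}\zeta(z_y-z_x)$ is an invertible power series. So the same computation applies to $\langle K_n,F\rangle_{\psi',X}$, with $\tau'=\tau_0$ and without the factor $\ve_\beta/\ve_\al$. By Lemma \ref{support lem} and \eqref{Omega}, this functional is a constant multiple of the sum of $F(\tau)/\theta_\tau(0)$ over the standard orderings.
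\end{proof}

\subsection{Thick pedestals}

\begin{prop}\label{strip prop}
Assume \eqref{resonant} with $b<p$. Then \eqref{condition} holds for all $m\ge0$.
\end{prop}
\begin{proof}
In this case $X$ is a Young diagram in the coordinates $(i,j)$, and the edges join neighboring boxes. Let $d(\tau)=0$. We claim that $\tau$ is standard.

Otherwise some edge is inverted. By (A1) and (A2), some diagonal $(x,x+p+q)$ is inverted. Then one of the edges $(x,x+q)$ and $(x+q,x+p+q)$ is inverted. The second triangle containing this edge has an inverted diagonal, which starts at $x-p$ or at $x+q$, respectively. Continuing, we obtain a sequence of boxes of $X$ along which $j-i$ grows without bound. This is impossible.

So $\Gamma(\tau,\tau_0)$ vanishes if $\tau$ is not standard. If $\tau$ is standard, it is given by \eqref{paths} with $x=\al$ and $y=\beta$. These two boxes lie in the same row, so only the chain along the row contributes, and $\Gamma(\tau,\tau_0)=1$. Now use Lemma \ref{reduction lem}.
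\end{proof}

\subsection{Cylindric pedestals}
The simplest example here is $p=q=1$, $\xi=2$, which gives the Virasoro algebra with $c=-2$. On a cylinder, the sequence constructed in the previous proof can close up, and additional orderings appear.

\begin{prop}\label{cylinder prop}
Assume \eqref{resonant} with $b=p$ and $\xi=Mpq$, where $M\in\Z_{\ge2}$. Then \eqref{condition} holds for all $m\ge0$.
\end{prop}
\begin{proof}
Now $S$ is a semigroup. If $y-x\in S$, then the sum \eqref{paths} is the coefficient of $t^{y-x}$ in $1/(1-t^p-t^q+t^{p+q})$. In particular,
\begin{equation}\label{count}
\text{the sum \eqref{paths} equals } l+1\ \text{ if }\ y-x=lpq,\quad l\in\Z_{\ge0}.
\end{equation}

Set $y_s=\al-s(p+q)$, so that $y_0=\al$ and $y_m=pq$. The set
\[
Z=S\setminus(p+q+S)=\{0,p,\dots,qp\}\cup\{0,q,\dots,pq\}
\]
is the ideal generated by $pq$. Since $\beta=\al+(M-1)pq$ is in $X$, we have $y_s+Z\subset X$ for $0\le s\le m$. Set
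\[
X_0=(\al+S)\cap X,\qquad X_s=y_s+Z\quad(1\le s\le m),\qquad Y_r=X\setminus(X_0\sqcup\dots\sqcup X_{r-1}).
\]
Each $X_s$ is a translate of an ideal. For $0\le r\le m$, the set $Y_r$ is an ideal containing $pq$ and $y_r+Z$. Let $\tau_r$ be the ordering which lists the blocks $X_0,\dots,X_{r-1},Y_r$ one after another, each in increasing order.

\medskip

First, we reduce to these orderings. Suppose that $\Gamma(\tau,\tau')\ne0$ for some $\tau'$. We show that $\tau$ has the same inverted edges and diagonals as one of $\tau_0,\dots,\tau_m$.

We have $d(\tau)=0$. By (A2), an edge $(x,x+p)$ with $x-q\notin S$ is not inverted, and the same holds with $p$ and $q$ exchanged. In particular, there are no inverted edges on the two paths $0,p,\dots,qp$ and $0,q,\dots,pq$.

Let $\eta(x)$ be the number of inverted edges on an increasing path from $0$ to $x$. By (A1), this number does not depend on the order of the steps. By the previous observation, it does not change when $q$ steps of length $p$ are replaced by $p$ steps of length $q$. So $\eta$ is well defined, $\eta(0)=\eta(pq)=0$, and $\iota_\tau(x,y)=\eta(y)-\eta(x)$ for all edges and diagonals.

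Call $x\in X$ a \emph{corner} if $x\ne0$ and all edges ending at $x$ are inverted. Let $x\ne\al$ be a corner. The expansion in \eqref{Gamma} must contain negative powers of $\ve_x$. They can only come from a pole along $\ve_x=\ve_y$, where $y$ precedes $x$ in $\tau$. Poles occur only at non-inverted edges and at inverted diagonals. Hence $x+p+q\in X$ and $\eta(x+p+q)=\eta(x)+1$.

We also have $\eta(x+p)=\eta(x)$. If $x-q\notin S$, this was noted above. Otherwise $\eta(x+p)\le\eta(x-q)+1=\eta(x)$. Similarly, $\eta(x+q)=\eta(x)$. Thus $x+p+q$ is again a corner.

It follows that each corner has the form $y_s$, $s\geq0$, with $\eta(y_s)=\eta(\al)-s$. Let $r$ be the maximum of $\eta$. For $1\le l\le r$, the minimal elements of the set $\{\eta\ge l\}$ are corners at which $\eta=l$. Therefore $\eta(\al)=r$, and this set equals $(y_{r-l}+S)\cap X$. Since $\eta(y_m)=0$, we have $r\le m$. So $\tau$ has the same inverted edges and diagonals as $\tau_r$.

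The standard orderings are those with $r=0$. By Lemma \ref{reduction lem}, it is now enough to show that the symmetric matrix $\Gamma_{rs}=\Gamma(\tau_r,\tau_s)$, $0\le r,s\le m$, is invertible.

\medskip

Let $r\le s$. The function in \eqref{Gamma} is the product of $\ve_\beta\ve_{pq}/(\ve_\al\ve_0)$, of the functions $\Omega$ of the blocks $X_0,\dots,X_{s-1},Y_s$, and of the cross factors
\[
\prod_{x\in Y_{l+1},\ y\in X_l,\ x<y}\omega_{xy}^{-1},\qquad 0\le l<r .
\]
Set $\ve_y=0$ for $y\in X_l$ in the $l$th cross factor. Each edge then gives $-\ve_x$ and each diagonal gives $-1/\ve_x$. By \eqref{S series} applied to $y_l+S$, the result is $\ve_{y_{l+1}+pq}/\ve_{y_{l+1}}$.

We take the residues block by block. At each step, the factors which involve only the current block have degree equal to minus its cardinality. So only the value just computed of the cross factor contributes. By \eqref{count}, the blocks give the following numbers.
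\begin{itemize}
\item The block $Y_0=X$ with the factor $\ve_\beta\ve_{pq}/(\ve_\al\ve_0)$ gives $M$.
\item The block $X_0$ with the factor $\ve_\beta/\ve_\al=(\ve_\beta/\ve_{\al+pq})(\ve_{\al+pq}/\ve_\al)$ gives $M-1$.
\item A block $X_l$, $l\ge1$, with the factor $\ve_{y_l+pq}/\ve_{y_l}$ gives $1$. Without this factor it gives $0$, since there is no pole in the first variable.
\item A block $Y_s$, $s\ge1$, with the factor $\ve_{pq}/\ve_0$ gives $1$. With the additional factor $\ve_{y_s+pq}/\ve_{y_s}$ it gives $2$.
\end{itemize}
Therefore
\[
\Gamma_{00}=M,\qquad \Gamma_{rr}=2(M-1)\quad(r\ge1),\qquad \Gamma_{r,r+1}=M-1,
\]
and $\Gamma_{rs}=0$ for $s>r+1$. The corresponding quadratic form is
\[
t_0^2+(M-1)\Bigl(\sum_{r=0}^{m-1}(t_r+t_{r+1})^2+t_m^2\Bigr).
\]
It is positive definite, so the matrix is invertible.
\end{proof}

\section{The proofs of Theorems \ref{main thm} and \ref{WN thm}}\label{sec:proof}

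The three kinds of pedestals cover all parameters which are not minimal.

\begin{prop}\label{final prop}
If $(h,\xi)$ is not minimal, then $\bar V_\xi$ has irreducible positive energy modules of all complex lowest conformal weights.
\end{prop}
\begin{proof}
By Proposition \ref{step prop} and Lemma \ref{family lem}, it is enough to find a permutation of the $h_i$ and a thickness $b$ with $bh_2\ne\xi$, such that \eqref{condition} holds for all $m\ge0$. Note that $\xi\neq h_i$ for all $i$. If $\xi\notin\Z_{\ge0}h_i+\Z_{\ge0}h_j$ for some $i\ne j$, we use Proposition \ref{thin prop}.

Suppose that $\xi$ belongs to all three semigroups. If $h_1,h_2$ were linearly independent over $\Q$, their intersection would be $\{0\}$. So $h_1/h_2\in\Q$. Condition \eqref{condition} is invariant under a common rescaling of $h$ and $\xi$. Thus we may assume that $h=(p,q,-p-q)$ with coprime positive integers $p,q$, and that $\xi\in\Z_{\ge0}p+\Z_{\ge0}q$. The values $\xi=bq$ with $1\le b\le p$ and $\xi=ap$ with $1\le a\le q$ are minimal, so they are excluded.

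If $p$ does not divide $\xi$, then $\xi=ap+bq$ with $1\le b<p$ and $a\ge1$, and we use Proposition \ref{strip prop}. If $q$ does not divide $\xi$, we exchange $p$ and $q$. In the remaining case $\xi=Mpq$ with $M\ge2$, and we use Proposition \ref{cylinder prop}.
\end{proof}

A rational or $C_2$-cofinite vertex operator algebra has only finitely many irreducible positive energy modules \cite{Z,DLM}, and the minimal models are rational and $C_2$-cofinite \cite{A1,A2}. So in both theorems the last assertion follows from the preceding ones.

\begin{proof}[Proof of Theorem \ref{main thm}]
If $c=0$, then $\xi=h_i$ for some $i$, so $(h,\xi)$ is minimal. In this case the conformal vector lies in the maximal ideal, and $\W_{c,\la}=\C$.

Let $c\ne0$. By Lemma \ref{ident lem}, we have $\W_{c,\la}\simeq\bar V_\xi$ for any numbering of the $h_i$. If $(h,\xi)$ is minimal, choose the numbering as in the definition. Then $\bar V_\xi$ is a minimal model by the first part of the same lemma. Otherwise, Proposition \ref{final prop} applies.
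\end{proof}

\begin{proof}[Proof of Theorem \ref{WN thm}]
If $k+N=1$, then the algebra generated by the fields \eqref{fields} with $h_3=0$ is simple \cite{FKRW}. In this case the Fock modules provide all conformal weights.

Otherwise, take $h=(k+N,-1,1-k-N)$ and $\xi=Nh_3$. By Lemma \ref{ident lem} and Proposition \ref{final prop}, it suffices to show that if $(h,\xi)$ is minimal, then $k$ is a non-degenerate admissible level. This is clear if the permutation in the definition fixes $h_3$. If it does not, then, up to exchanging $h_1$ and $h_2$, we have $\xi=N'h_1$, and there are two cases.

If $N'=1$, then $-h_1/h_2=N/(N+1)$, as required. If $N'>1$, then $h$ is proportional to $(Q-P,-Q,P)$ with coprime $P,Q\ge N'$. The equation $N'(Q-P)=NP$ shows that $P$ divides $N'$. Hence $P=N'$ and $Q-P=N$. Thus $-h_1/h_2=N/Q$, where $Q>N$ is coprime to $N$.
\end{proof}

\end{document}
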